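\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Zjs}{\mathcal{Z}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\rk}{rk}
\renewcommand{\labelenumi}{\textup{(\roman{enumi})}}

\begin{document}
\title{Property (SI) and $\Zjs$-absorption of nuclear C$^*$-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a unital separable simple infinite-dimensional nuclear C$^*$-algebra with a tracial state is $\Zjs$-absorbing as soon as it has property (SI). Thus all four conditions in the theorem of Matui and Sato are equivalent with no restriction on the trace simplex. Strict comparison can moreover be relaxed to $m$-comparison or to local weak comparison. We also show that finite real rank, finite stable rank and finite radius of comparison each imply uniform property $\Gamma$ for these algebras.
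\end{abstract}

\section{Introduction}\label{Sec1}

The Jiang-Su algebra $\Zjs$ \cite{JS} marks the boundary of Elliott's classification program: the simple nuclear C$^*$-algebras which the program classifies are $\Zjs$-absorbing, that is, they satisfy $A\otimes\Zjs\cong A$. One would therefore like to recognize $\Zjs$-absorption from as little information as possible. M. R\o rdam \cite{Ror} showed that it implies strict comparison, and the converse was part of the Toms-Winter conjecture.

H. Matui and Y. Sato \cite{MS} proved the converse for algebras with finitely many extremal traces. For such algebras they also characterized $\Zjs$-absorption by two conditions on central sequences, namely excision of completely positive maps and property (SI). The implication from strict comparison to $\Zjs$-absorption was later extended to compact finite-dimensional extreme boundaries \cite{KR,Sato,TWW}, to certain countable-dimensional boundaries \cite{Lin}, and to algebras with uniform property $\Gamma$ \cite{CETW}. In 2026 it was proved in general by OpenAI \cite{OAI1,OAI2}, and also by S. Evington, S. Hua, C. Schafhauser, A. Seth, A. Tikuisis and S. White \cite{EHSSTW} in combination with a theorem of H. Thiel \cite{Thiel}.

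These proofs start from comparison of positive elements in $A$. Property (SI) is a consequence of strict comparison which concerns central sequences only. To our knowledge, it has been shown to give $\Zjs$-absorption only in the presence of uniform property $\Gamma$, and A. S. Toms \cite{Toms26} has shown that uniform property $\Gamma$ can fail. In this paper we prove that property (SI) forces uniform property $\Gamma$. This removes the tracial hypothesis from the whole of \cite[Theorem 1.1]{MS}, and lets us add two formally weaker conditions to the list.

\begin{theorem}\label{ThmMain}
Let $A$ be a unital separable simple infinite-dimensional nuclear C$^*$-algebra with $T(A)\neq\emptyset$. The following conditions are equivalent.
\begin{enumerate}
\item $A\otimes\Zjs\cong A$.
\item $A$ has strict comparison.
\item Every completely positive map $A\to A$ can be excised in small central sequences.
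\item $A$ has property (SI).
\item If $(e_n)_n$ is a central sequence of positive contractions with $\max_{\tau\in T(A)}\tau(e_n)\to0$, then $(1-e_n)_n$ is full in the central sequence algebra $A_\infty$.
\item There is $m\in\N$ with the following property. For each $\gamma>0$ there is $\delta>0$ such that $a\precsim b\otimes1_m$ whenever $a,b\in A_+$ satisfy $d_\tau(a)<\delta$ and $d_\tau(b)>\gamma$ for all $\tau\in T(A)$.
\end{enumerate}
\end{theorem}

Here $T(A)$ is the set of tracial states, and $d_\tau(a)=\lim_n\tau(a^{1/n})$ for $a\in M_k(A)_+$, with $\tau$ unnormalized on matrices. We write $a\precsim b$ if $r_n^*br_n\to a$ for some matrices $r_n$ over $A$, and $b\otimes1_m$ for the direct sum of $m$ copies of $b$. {\it Strict comparison} means that $a\precsim b$ whenever $d_\tau(a)<d_\tau(b)$ for all $\tau\in T(A)$. The {\it radius of comparison} is finite if there is $r>0$ such that $a\precsim b$ whenever $d_\tau(a)+r<d_\tau(b)$ for all $\tau\in T(A)$. Conditions (iii) and (iv) are recalled in Definition \ref{DefSI}.

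The equivalence of (i) and (ii) is the recent result described above, and (i)$\Rightarrow$(iii)$\Rightarrow$(iv) is in \cite{MS}. What is new is that each of (iii)--(vi) implies (i). Condition (vi) follows at once from W. Winter's $m$-comparison \cite{Win}, and from the local weak comparison of E. Kirchberg and M. R\o rdam \cite{KR}. So both of these imply $\Zjs$-absorption, with no divisibility assumption.

The method also applies to many algebras which are not $\Zjs$-absorbing. We denote the uniform tracial ultrapower of $A$ by $A^\omega$.

\begin{theorem}\label{ThmGamma}
Let $A$ be a unital simple infinite-dimensional C$^*$-algebra with $T(A)\neq\emptyset$. Suppose that one of the following holds.
\begin{itemize}
\item[\textup{(a)}] $A$ has finite radius of comparison.
\item[\textup{(b)}] $A$ has finite real rank, or finite stable rank.
\item[\textup{(c)}] $A^\omega$ has finite real rank.
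\end{itemize}
Then $A^\omega$ has real rank zero. If $A$ is also separable and nuclear, then $A$ has uniform property $\Gamma$.
\end{theorem}

The closest earlier results are these. X. Fu \cite{Fu} obtained real rank zero of the tracial sequence algebra from stable rank one. A. Vaccaro \cite{Vac} obtained uniform property $\Gamma$ from stable rank one and a tracial form of locally finite nuclear dimension. E. Kessinger and A. S. Toms \cite{KT} obtained it for approximately subhomogeneous algebras of subquadratic dimension growth. Finally, the preprint \cite{OAI1} shows that real rank zero of $A^\omega$ implies uniform property $\Gamma$ for simple nuclear $A$. We use this last theorem as stated in Theorem \ref{ThmKnown}; it is the only result from 2026 on which our proofs depend. Our task is to establish its hypothesis.

Our main device is a general position argument (Proposition \ref{PropMain}). Given $b,b_0\in A_+$, we show that a generic element of $\overline{bAb_0}$ has rank bounded below at every trace where $b$ is large, with a bound independent of $b$. Near one trace, $\overline{bAb}$ contains large matrix cones. We use them to rearrange an element of $\overline{bAb_0}$ into a row over $A$, and rows can be perturbed under weak hypotheses. The local conclusions are open and dense conditions, so they can be imposed simultaneously without any partition of unity on $T(A)$. The argument may be viewed as an abstract substitute for the dimension count in \cite{KT}. Its goal is related to the ideal-filteredness of H. Thiel and E. Vilalta \cite{TV}.

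The other ingredient is the case $f_n=1-e_n$ of property (SI), which says that a tracially small element can be moved off itself. This is a central form of the stability criterion of J. Hjelmborg and M. R\o rdam \cite{HR}, and it supplies the perturbations that we need.

We end the introduction with notation. As in \cite{MS}, let $A^\infty=\ell^\infty(\N,A)/c_0(\N,A)$ and $A_\infty=A^\infty\cap A'$. Representatives of elements of $A_\infty$ are called central sequences. Put $\|x\|_{2,u}=\max_{\tau\in T(A)}\tau(x^*x)^{1/2}$ and
\[
J=\{(x_n)_n\in A^\infty\mid \lim_{n\to\infty}\|x_n\|_{2,u}=0\}.
\]
We fix a free ultrafilter $\omega$ on $\N$ and set
\[
A^\omega=\ell^\infty(\N,A)/\{(x_n)_n\mid\lim_{n\to\omega}\|x_n\|_{2,u}=0\}.
\]
The algebra $A$ has {\it uniform property $\Gamma$} \cite{CETWW,CETW} if for each $k$ there are projections $p_1,\dots,p_k\in A^\omega\cap A'$ with sum $1$ such that $\tau(ap_i)=\tau(a)/k$ for all $a\in A$ and all limit traces $\tau$. For $\theta>0$ we let $g_\theta(t)=\min\{1,t/\theta\}$.

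\section{Perturbation of ranks}\label{Sec2}

In Sections \ref{Sec2} and \ref{Sec3}, $A$ is a unital simple infinite-dimensional C$^*$-algebra with $T(A)\neq\emptyset$. For $x\in A$ and $\tau\in T(A)$ we put $\rk_\tau(x)=d_\tau(x^*x)$. This is the trace of the support projection of $x$ in $\pi_\tau(A)''$, where $\pi_\tau$ is the GNS representation. We usually omit $\pi_\tau$.

\begin{definition}\label{DefRP}
We say that $A$ has {\it property (RP)} if there are $K\in\N$ and $\delta_0>0$ for which the following holds. Let $c\in A$ be a positive contraction with $d_\tau(c)<\delta_0$ for all $\tau\in T(A)$, let $r_1,\dots,r_K\in A$, and let $\eps>0$. Then there are $y_1,\dots,y_K\in A$ with $\|y_k\|\leq\eps$ and
\[
2\sum_{k=1}^K\rk_\tau\bigl(c(r_k+y_k)\bigr)\geq\tau(c)-2\eps,\qquad\tau\in T(A).
\]
\end{definition}

The letters stand for rank perturbation. Sufficient conditions are given in Lemmas \ref{LemUFRP} and \ref{LemRR}. The aim of this section is the next proposition, in which it is essential that $\delta$ does not depend on $b$.

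\begin{proposition}\label{PropMain}
Suppose that $A$ has property (RP). For each $\eps>0$ there is $\delta>0$ with the following property. For every positive contraction $b\in A$ there is a positive contraction $c\in\overline{bAb}$ such that
\begin{itemize}
\item $d_\tau(c)<\eps$ for all $\tau\in T(A)$;
\item $\tau(\chi_{\{1\}}(c))>\delta$ for all $\tau\in T(A)$ with $\tau(b)\geq\eps$.
\end{itemize}
\end{proposition}

The proof uses two lemmas, both of which are standard.

\begin{lemma}\label{LemRank}
Let $x,y\in A$, $a\in A_+$ and $\tau\in T(A)$.
\begin{enumerate}
\item We have $\rk_\tau(x^*)=\rk_\tau(x)$, $\rk_\tau(xy)\leq\min\{\rk_\tau(x),\rk_\tau(y)\}$ and $\rk_\tau(x+y)\leq\rk_\tau(x)+\rk_\tau(y)$.
\item If $h=h^*\leq a$, then $d_\tau(h_+)\leq d_\tau(a)$.
\item If $Y\subset T(A)$ is compact and $\delta>0$, then $\{z\in A\mid\rk_\sigma(z)>\delta\text{ for all }\sigma\in Y\}$ is open. If $a$ belongs to this set, then so does $(a-\theta)_+$ for some $\theta>0$.
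\end{enumerate}
\end{lemma}
\begin{proof}
Part (i) follows from comparison of support projections. Part (ii) follows from $h_+^2\leq h_+^{1/2}ah_+^{1/2}$. The function $(z,\sigma)\mapsto\rk_\sigma(z)=\sup_{\theta>0}\sigma(g_\theta(z^*z))$ is jointly lower semicontinuous, so the set in (iii) is open by compactness of $Y$. The last assertion holds because $(a-\theta)_+\to a$ as $\theta\to0$.
\end{proof}

\begin{lemma}\label{LemCone}
Let $b\in A$ be a nonzero positive contraction, $\tau_0\in T(A)$ and $N\in\N$. There are contractions $w_1,\dots,w_N\in\overline{bAb}$ and positive contractions $e,a\in\overline{bAb}$ such that
\[
w_i^*w_j=\delta_{i,j}e,\qquad ae=a,\qquad\tau_0(a)>\frac{\tau_0(b)}{2N},
\]
and $d_\tau(a)\leq1/N$ for all $\tau\in T(A)$.
\end{lemma}
\begin{proof}
Since $A$ has no nonzero finite-dimensional representation, $\mathcal{N}=\pi_{\tau_0}(A)''$ is of type II$_1$. Let $P\in\mathcal N$ be the support projection of $b$. Then $P\mathcal{N}P$ is the weak closure of $\overline{bAb}$, and it contains a unital copy of $M_N$.

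Let $D$ be the C$^*$-algebra of bounded sequences in $\overline{bAb}$ which converge in $\mathcal N$ for the $2$-norm of $\tau_0$. By Kaplansky's density theorem the limit map $D\to P\mathcal{N}P$ is a surjective homomorphism. The cone $C_0((0,1])\otimes M_N$ is projective \cite[Theorem 10.2.1]{Lor}, so the homomorphism $f\otimes x\mapsto f(1)x$ lifts to $D$. This gives homomorphisms $\Phi_n:C_0((0,1])\otimes M_N\to\overline{bAb}$ with
\[
\lim_{n\to\infty}\tau_0(\Phi_n(f\otimes e_{1,1}))=f(1)\tau_0(P)/N.
\]
Note that $\tau_0(P)\geq\tau_0(b)>0$. Let $f(t)=(2t-1)_+$ and $g=g_{1/2}$, so that $fg=f$. For large $n$ put
\[
w_i=\Phi_n(g^{1/2}\otimes e_{i,1}),\qquad e=\Phi_n(g\otimes e_{1,1}),\qquad a=\Phi_n(f\otimes e_{1,1}).
\]
The first three assertions are clear. The elements $\Phi_n(f\otimes e_{i,i})$ are mutually orthogonal and have the same rank at every trace, which gives the last one.
\end{proof}

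\begin{proof}[Proof of Proposition \ref{PropMain}]
Let $K$ and $\delta_0$ be as in Definition \ref{DefRP}. Lemma \ref{LemCone}, applied to the unit, gives a nonzero $b_0\in A_+$ with $d_\tau(b_0)<\eps$ for all $\tau\in T(A)$. As $A$ is simple and unital, there are $v_1,\dots,v_L\in b_0A$ with $\sum_lv_l^*v_l=1$. Fix $N\geq KL$ with $1/N<\delta_0$, and set
\[
\delta=\frac{\eps}{8NKL}.
\]
Now let $b$ be given. Put
\[
Y=\{\tau\in T(A)\mid\tau(b)\geq\eps\},\qquad E=\overline{bA}\cap\overline{Ab_0}.
\]
We may assume that $Y\neq\emptyset$. For a closed set $U\subset T(A)$, the set
\[
E_U=\{x\in E\mid\rk_\tau(x)>\delta\text{ for all }\tau\in U\}
\]
is open in the Banach space $E$ by Lemma \ref{LemRank}. We claim that each $\tau_0\in Y$ has a closed neighborhood $U$ for which $E_U$ is dense in $E$.

Take $w_i$, $e$ and $a$ from Lemma \ref{LemCone}, and let $U=\{\tau\mid\tau(a)\geq\eps/2N\}$. This is a closed neighborhood of $\tau_0$. Relabel $KL$ of the elements $w_i$ as $w_{k,l}$, where $1\leq k\leq K$ and $1\leq l\leq L$. For $x\in E$ define
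\[
r_k(x)=\sum_{l=1}^Lw_{k,l}^*xv_l,\qquad k=1,\dots,K.
\]
Then $\rk_\tau(r_k(x))\leq L\rk_\tau(x)$ for all $\tau$. Fix $x\in E$ and $0<\eta<\eps/8N$. Since $d_\tau(a)<\delta_0$ for all $\tau$, property (RP) gives $y_k\in A$ with $\|y_k\|\leq\eta$ and
\[
2\sum_{k=1}^K\rk_\tau\bigl(a(r_k(x)+y_k)\bigr)\geq\tau(a)-2\eta>\frac{\eps}{4N},\qquad\tau\in U.
\]
Set
\[
x'=x+\sum_{k=1}^K\sum_{l=1}^Lw_{k,l}y_kv_l^*.
\]
Then $x'\in E$ and $\|x'-x\|\leq KL\eta$. The relations for $w_{k,l}$ and $v_l$ give $r_k(x')=r_k(x)+ey_k$, and hence $ar_k(x')=a(r_k(x)+y_k)$. It follows that $2KL\rk_\tau(x')>\eps/4N$ for $\tau\in U$, that is, $x'\in E_U$. Since $\eta$ can be arbitrarily small, the claim is proved.

Finitely many of these neighborhoods cover the compact set $Y$, and a finite intersection of dense open sets is dense. So there is $x\in E$ with $\rk_\tau(x)>\delta$ for all $\tau\in Y$. By Lemma \ref{LemRank}(iii) there is $\theta>0$ with $d_\tau((xx^*-\theta)_+)>\delta$ for all $\tau\in Y$. Put $c=g_\theta(xx^*)\in\overline{bAb}$. The projection $\chi_{\{1\}}(c)$ dominates the support of $(xx^*-\theta)_+$, which gives the second assertion. Since $x\in\overline{Ab_0}$, we have $d_\tau(c)=\rk_\tau(x)\leq d_\tau(b_0)<\eps$ for all $\tau\in T(A)$.
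\end{proof}

\begin{remark}
The number of neighborhoods needed to cover $Y$ does not enter the value of $\delta$. It affects only the size of $\theta$, which is harmless. This is why no assumption on the dimension or the shape of $T(A)$ is needed.
\end{remark}

\section{Real rank zero and uniform property $\Gamma$}\label{Sec3}

In this section we use Proposition \ref{PropMain} to construct projections in $A^\omega$. Starting from a positive contraction, we repeatedly shrink the part of it which lies strictly between $0$ and $1$.

\begin{lemma}\label{LemProj}
Suppose that $A$ has property (RP). Let $h\in A$ be self-adjoint, let $\eta,\eps>0$, and put $a^\pm=(\pm h-\eta)_+$. There is a positive contraction $p\in A$ such that
\[
pa^+=a^+,\qquad pa^-=0,\qquad\sup_{\tau\in T(A)}d_\tau(p-p^2)\leq3\eps.
\]
\end{lemma}
\begin{proof}
Let $\mathcal{P}$ be the set of positive contractions $p\in A$ with $pa^+=a^+$ and $pa^-=0$. It contains a continuous function of $h$, so it is not empty. For $p\in\mathcal P$ put $u(p)=\sup_\tau d_\tau(p-p^2)\leq1$. Let $\delta$ be the constant which Proposition \ref{PropMain} gives for $\eps$. We show that for each $p\in\mathcal{P}$ there is $p'\in\mathcal{P}$ with
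\begin{equation}\label{EqStep}
u(p')\leq\max\{3\eps,\,u(p)-\delta\}.
\end{equation}
The lemma then follows by finitely many iterations.

Choose continuous functions $f,g:[0,1]\to[0,1]$ such that $f=0$ on $[0,1/3]$, $f=1$ on $[2/3,1]$, $g=1$ on $[1/3,2/3]$, and $g(0)=g(1)=0$. Put $q=f(p)\in\mathcal P$ and $b=g(p)$. Take $c\in\overline{bAb}$ as in Proposition \ref{PropMain}, and define
\[
p'=1-(1-c)(1-q)(1-c).
\]
This is a positive contraction. Since $ba^\pm=0$, we have $ca^\pm=0$, and so $p'\in\mathcal{P}$. Fix $\tau\in T(A)$; we work in $\pi_\tau(A)''$.

Suppose first that $\tau(b)\geq\eps$. Put $P_0=\chi_{\{0\}}(p)$, $P_1=\chi_{\{1\}}(p)$ and $Q=\chi_{\{1\}}(c)$. From $bP_i=0$ we get $cP_i=0$. Thus $P_0$, $P_1$ and $Q$ are mutually orthogonal, and
\[
p'P_0=0,\qquad p'P_1=P_1,\qquad p'Q=Q.
\]
Therefore
\[
d_\tau(p'-p'^2)\leq1-\tau(P_0)-\tau(P_1)-\tau(Q)\leq d_\tau(p-p^2)-\delta.
\]

Suppose next that $\tau(b)<\eps$. Then $d_\tau(q-q^2)\leq\tau(b)<\eps$. For $i=0,1$ put $R_i=\chi_{\{i\}}(q)\wedge\chi_{\{0\}}(c)$. These projections are orthogonal, $p'R_0=0$ and $p'R_1=R_1$. Moreover $\tau(R_i)\geq\tau(\chi_{\{i\}}(q))-d_\tau(c)$. Therefore
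\[
d_\tau(p'-p'^2)\leq1-\tau(R_0)-\tau(R_1)\leq d_\tau(q-q^2)+2d_\tau(c)<3\eps.
\]
This proves \eqref{EqStep}.
\end{proof}

\begin{theorem}\label{ThmRR0}
If $A$ has property (RP), then $A^\omega$ has real rank zero.
\end{theorem}
\begin{proof}
Let $h\in A^\omega$ be self-adjoint, with a self-adjoint lift $(h_n)_n$, and let $\eta>0$. Apply Lemma \ref{LemProj} to $h_n$, $\eta$ and $1/n$ to get $p_n$. Since $\|p_n-p_n^2\|_{2,u}^2\leq3/n$, the sequence $(p_n)_n$ defines a projection $p\in A^\omega$. With $a^\pm=(\pm h-\eta)_+$ we have $a^+\in pA^\omega p$ and $a^-\in(1-p)A^\omega(1-p)$. Hence
\[
h'=(a^++\eta p)-(a^-+\eta(1-p))
\]
is self-adjoint and invertible, and $\|h-h'\|\leq2\eta$.
\end{proof}

Nuclearity enters through the following two known results.

\begin{theorem}\label{ThmKnown}
Suppose in addition that $A$ is separable and nuclear.
\begin{itemize}
\item[\textup{(a)}] \textup{(\cite[Theorem 1.1]{OAI1})} If $A^\omega$ has real rank zero, then $A$ has uniform property $\Gamma$.
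\item[\textup{(b)}] \textup{(\cite[Theorem 4.6]{CETW})} If $A$ has uniform property $\Gamma$, then $M_k$ embeds unitally into $A^\omega\cap A'$ for every $k\in\N$.
\end{itemize}
\end{theorem}

In \cite{OAI1}, part (a) is stated for stably finite $A$ and for the ultrapower of the uniform tracial completion of $A$. Our $A$ is stably finite because it has a faithful trace. The two ultrapowers are canonically isomorphic \cite[Proposition 5.7]{CCEGSTW}.

\begin{corollary}\label{CorOrderZero}
Suppose that $A$ is separable and nuclear and has property (RP). Then $A$ has uniform property $\Gamma$, and the following holds.
\begin{itemize}
\item[\textup{(M)}] For each $k\in\N$ there is a completely positive contractive order zero map $\psi:M_k\to A_\infty$ with $1-\psi(1)\in J$.
\end{itemize}
\end{corollary}
\begin{proof}
By Theorems \ref{ThmRR0} and \ref{ThmKnown}, $A$ has uniform property $\Gamma$ and $M_k$ embeds unitally into $A^\omega\cap A'$. The relative commutant of $A$ in its norm ultrapower maps onto $A^\omega\cap A'$ \cite[Propositions 4.5 and 4.6]{KR}. By projectivity of cones, the embedding therefore lifts to contractive order zero maps $\psi_n:M_k\to A$ with
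\[
\lim_{n\to\omega}\|[\psi_n(x),a]\|=0,\qquad\lim_{n\to\omega}\|1-\psi_n(1)\|_{2,u}=0
\]
for all $x\in M_k$ and $a\in A$. As $A$ is separable, a subsequence of $(\psi_n)_n$ gives the required map.
\end{proof}

\section{Proof of (iv)$\Rightarrow$(v)$\Rightarrow$(vi)$\Rightarrow$(i) of Theorem \ref{ThmMain}}\label{Sec4}

We first recall the two notions from \cite{MS} which appear in Theorem \ref{ThmMain}.

\begin{definition}[{\cite[Definitions 2.1 and 4.1]{MS}}]\label{DefSI}
Let $A$ be unital and separable with $T(A)\neq\emptyset$. Call a pair of positive contractions $e=(e_n)_n$ and $f=(f_n)_n$ in $A_\infty$ {\it admissible} if $e\in J$ and
\[
\lim_{j\to\infty}\liminf_{n\to\infty}\min_{\tau\in T(A)}\tau(f_n^j)>0.
\]
The algebra $A$ has {\it property (SI)} if every admissible pair admits $s\in A_\infty$ with $s^*s=e$ and $fs=s$. A completely positive map $\varphi:A\to A$ can be {\it excised in small central sequences} if every admissible pair admits $s\in A^\infty$ with $fs=s$ and $s^*as=\varphi(a)e$ for all $a\in A$.
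\end{definition}

The following condition links Theorem \ref{ThmMain} to the previous sections. The letters stand for uniform fullness.

\begin{definition}\label{DefUF}
A unital C$^*$-algebra $A$ with $T(A)\neq\emptyset$ has {\it property (UF)} if there are $K\in\N$ and $\delta>0$ such that $1\precsim(1-e)\otimes1_K$ for every positive contraction $e\in A$ with $\max_{\tau\in T(A)}\tau(e)<\delta$.
\end{definition}

Note that $1\precsim(1-e)\otimes1_K$ holds exactly when $\sum_{k=1}^Kx_k(1-e)x_k^*$ is invertible for some $x_k\in A$. In that case the $x_k$ can be chosen so that the sum is $1$.

\begin{lemma}\label{LemUFRP}
Property (UF) implies property (RP).
\end{lemma}
\begin{proof}
Let $K$ and $\delta$ be as in Definition \ref{DefUF}. We verify Definition \ref{DefRP} with the same $K$ and with $\delta_0=\delta/K$. Let $c$, $r_k$ and $\eps$ be given. The element $z=\sum_kr_k^*c^2r_k$ satisfies $d_\tau(z)\leq Kd_\tau(c)<\delta$ for all $\tau$. Choose $\theta>0$ with $2K\theta^{1/2}\leq\eps^3$, and put $e=g_\theta(z)$. Then $\tau(e)<\delta$ for all $\tau$, so there are $x_k\in A$ for which the elements $u_k=x_k(1-e)^{1/2}$ satisfy $\sum_ku_ku_k^*=1$. Since $z(1-e)\leq\theta(1-e)$, we have
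\[
\|u_kr_k^*c\|^2\leq\|u_kzu_k^*\|\leq\theta\|u_ku_k^*\|\leq\theta.
\]
Put $y_k=\eps u_k$. Then $\|y_k\|\leq\eps$ and
\[
\sum_{k=1}^Kc(r_k+y_k)(r_k+y_k)^*c\geq\eps^2c^2-2K\eps\theta^{1/2}\geq\eps^2(c^2-\eps^2).
\]
By Lemma \ref{LemRank}(i) and (ii), for every $\tau\in T(A)$,
\[
\sum_{k=1}^K\rk_\tau\bigl(c(r_k+y_k)\bigr)\geq d_\tau((c^2-\eps^2)_+)=d_\tau((c-\eps)_+)\geq\tau(c)-\eps.\qedhere
\]
\end{proof}

For the rest of this section $A$ is as in Theorem \ref{ThmMain}. The next lemma is the sequence version of the $\sigma$-ideal property in \cite[Proposition 4.6]{KR}.

\begin{lemma}\label{LemSigma}
For any $s_1,s_2,\ldots\in J$ there is a positive contraction $e\in J\cap A_\infty$ with $es_i=s_i$ for all $i$.
\end{lemma}
\begin{proof}
Let $(a_i)_i$ be dense in $A$, and let $D\subset A^\infty$ be generated by $A$ and the $s_i=(s_{i,n})_n$. A quasicentral approximate unit of $D\cap J$ provides positive contractions $u_j\in J$ with $\|[u_j,a_i]\|<1/j$ and $\|u_js_i-s_i\|<1/j$ for $i\leq j$. Lift $u_j$ to positive contractions $(u_{j,n})_n$. Choose $N_1<N_2<\cdots$ such that, for $n\geq N_j$, the same inequalities hold in the $n$th coordinate and $\|u_{j,n}\|_{2,u}<1/j$. Put $e_n=u_{j,n}$ for $N_j\leq n<N_{j+1}$.
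\end{proof}

\begin{lemma}\label{LemToUF}
Each of conditions (v) and (vi) of Theorem \ref{ThmMain} implies property (UF), and hence condition (M).
\end{lemma}
\begin{proof}
Assume (v), and suppose that (UF) fails. Then there are positive contractions $e_n\in A$ with $\max_\tau\tau(e_n)<1/n$ and $1\not\precsim(1-e_n)\otimes1_n$. The element $e=(e_n)_n$ lies in $J$. By Lemma \ref{LemSigma} there is a positive contraction $e'\in J\cap A_\infty$ with $e'e=e$, and then $1-e'\leq1-e$. By (v) there are $K\in\N$ and $x_k=(x_{k,n})_n\in A_\infty$ with
\[
1=\sum_{k=1}^Kx_k(1-e')x_k^*\leq\sum_{k=1}^Kx_k(1-e)x_k^*.
\]
So $\sum_kx_{k,n}(1-e_n)x_{k,n}^*$ is invertible for all large $n$, which is a contradiction.

Assume (vi), and take $\delta<1$ corresponding to $\gamma=1/2$. Let $e\in A$ be a positive contraction with $\max_\tau\tau(e)<\delta/2$. For all $\tau$ we have $d_\tau((e-1/2)_+)<\delta$ and $d_\tau(1-e)>1/2$. Hence $(e-1/2)_+\precsim(1-e)\otimes1_m$. Since $(1-e)+(e-1/2)_+\geq1/2$, we get $1\precsim(1-e)\otimes1_{m+1}$.

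Condition (M) now follows from Lemma \ref{LemUFRP} and Corollary \ref{CorOrderZero}.
\end{proof}

\begin{proof}[Proof of (iv)$\Rightarrow$(v) of Theorem \ref{ThmMain}]
Let $e\in J\cap A_\infty$ be a positive contraction. Since $\tau((1-e_n)^j)\geq1-j\tau(e_n)$, the pair $e$, $1-e$ is admissible. Property (SI) gives $s\in A_\infty$ with $s^*s=e$ and $(1-e)s=s$. Then $1=(1-e)+s^*(1-e)s$, so $1-e$ is full.
\end{proof}

The next proof passes from divisibility in $A_\infty$ to comparison in $A$. This type of argument goes back to \cite{Ror}; see also \cite{KR2}.

\begin{proof}[Proof of (v)$\Rightarrow$(vi) of Theorem \ref{ThmMain}]
By Lemma \ref{LemToUF} we have maps $\psi_k:M_k\to A_\infty$ as in (M) for all $k$. By Lemma \ref{LemSigma} there is a positive contraction $e\in J\cap A_\infty$ which acts as a unit on every $1-\psi_k(1)$. Thus $1-e\leq\psi_k(1)$ for all $k$. By (v) there is $K\in\N$ with $1\precsim(1-e)\otimes1_K$ in $A_\infty$. Put $x_k=\psi_k(e_{1,1})$. As $\psi_k(1)$ is Cuntz equivalent to $x_k\otimes1_k$, we obtain
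\begin{equation}\label{EqDiv}
x_k\otimes1_k\precsim1\precsim x_k\otimes1_{kK}\quad\text{in }A_\infty,
\end{equation}
where $K$ does not depend on $k$.

Let $a,b\in A_+$ satisfy $Kd_\tau(a)<d_\tau(b)$ for all $\tau\in T(A)$. Let $\eps>0$ and $a'=(a-\eps)_+$. We first recall why
\begin{equation}\label{EqStable}
a'\otimes1_{kK}\precsim b\otimes1_k\quad\text{for some }k\in\N.
\end{equation}
If $d$ is a normalized dimension function on $A$, then $x\mapsto\sup_{t>0}d((x-t)_+)$ is a lower semicontinuous dimension function \cite[Proposition 4.1]{Ror92}. By \cite{BH,Haa} it equals $d_\tau$ for some $\tau\in T(A)$. So $Kd(a')\leq Kd_\tau(a)<d_\tau(b)\leq d(b)$. Since $b$ is full, \cite[Proposition 2.1]{OPR} yields \eqref{EqStable}.

Elements of $A$ commute with elements of $A_\infty$. Hence a Cuntz subequivalence over one of these algebras may be multiplied by a positive element of the other. From \eqref{EqDiv} and \eqref{EqStable} we get
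\[
a'\precsim a'x_k\otimes1_{kK}\precsim bx_k\otimes1_k\precsim b\quad\text{in }A^\infty.
\]
Passing to representatives gives $a'\precsim b$ in $A$. As $\eps$ was arbitrary, $a\precsim b$. Thus (vi) holds with $m=1$ and $\delta=\gamma/K$.
\end{proof}

For the last implication we need what Matui and Sato proved for a general trace simplex.

\begin{theorem}[\cite{MS}]\label{ThmMS}
Suppose that $A$ satisfies condition (M).
\begin{itemize}
\item[\textup{(a)}] If $A$ has property (SI), then $A\otimes\Zjs\cong A$.
\item[\textup{(b)}] Suppose that, whenever $e_n,f_n\in A$ are positive contractions with
\[
\lim_{n\to\infty}\sup_{\tau\in T(A)}d_\tau(e_n)=0,\qquad\liminf_{n\to\infty}\min_{\tau\in T(A)}d_\tau(f_n)>0,
\]
there are $r_n\in A$ with $\|r_n^*f_nr_n-e_n\|\to0$. Then $A$ has property (SI).
\end{itemize}
\end{theorem}

Part (a) is proved in \cite[Section 4]{MS}. Part (b) is \cite[Remark 2.6]{MS} together with the proofs of (ii)$\Rightarrow$(iii)$\Rightarrow$(iv) there. Those proofs use finiteness of the set of extremal traces only through the conclusion of \cite[Lemma 3.3]{MS}, and that conclusion follows from (M). Indeed, lift $\psi$ to order zero maps $\psi_n$. Then for each $j\in\N$, uniformly in $\tau$,
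\[
|\tau(\psi_n(e_{1,1})^j)-1/k|=\tau(1-\psi_n(1)^j)/k\to0.
\]

\begin{proof}[Proof of (vi)$\Rightarrow$(i) of Theorem \ref{ThmMain}]
By Lemma \ref{LemToUF}, $A$ satisfies (M). By Theorem \ref{ThmMS}, it is enough to show that (vi) holds with $1$ in place of $m$.

Let $\gamma>0$, and let $\delta$ be the constant which (vi) gives for $\gamma/2m$. Let $a,b\in A_+$ satisfy $d_\tau(a)<\delta$ and $d_\tau(b)>\gamma$ for all $\tau$. By Lemma \ref{LemRank}(iii) there is $\theta>0$ such that $b'=g_\theta(b)$ satisfies $\min_\tau\tau(b')>\gamma$. Take $\psi:M_m\to A_\infty$ as in (M), and represent $b'\psi(e_{1,1})$ by positive contractions $(b_n)_n$.

The elements $b'\psi(e_{i,i})$ are mutually orthogonal, and each has the form $zz^*$ with $z^*z=b'\psi(e_{1,1})$. Their sum is $b'\psi(1)$, which differs from $b'$ by an element of $J$. Hence $(b_n)_n\otimes1_m\precsim b$ in $A^\infty$, and
\[
\lim_{n\to\infty}\max_{\tau\in T(A)}|m\tau(b_n)-\tau(b')|=0.
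\]
For large $n$ the element $b''=(b_n-\gamma/2m)_+$ therefore satisfies $b''\otimes1_m\precsim b$ in $A$, and
\[
d_\tau(b'')\geq\tau(b_n)-\gamma/2m>\gamma/2m,\qquad\tau\in T(A).
\]
By (vi), $a\precsim b''\otimes1_m\precsim b$.
\end{proof}

The remaining implications of Theorem \ref{ThmMain} are known or immediate. We have (i)$\Rightarrow$(ii) by \cite[Corollary 4.6]{Ror}, and (ii)$\Rightarrow$(vi) is obvious. The implication (i)$\Rightarrow$(iii) is \cite[Theorem 4.2]{MS}, and (iii)$\Rightarrow$(iv) is proved in \cite[Section 4]{MS} by excising the identity map. Neither uses any restriction on $T(A)$. This completes the proof of Theorem \ref{ThmMain}.

\section{C$^*$-algebras with finite real rank or finite radius of comparison}\label{Sec5}

In this section we prove Theorem \ref{ThmGamma}. Recall from \cite{BP} that a unital C$^*$-algebra has real rank less than $K$ if every $K$-tuple of self-adjoint elements can be approximated by self-adjoint tuples whose sum of squares is invertible. The entries in Definition \ref{DefRP} need not be self-adjoint, so we have to symmetrize them.

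\begin{lemma}\label{LemRR}
Let $A$ be a unital C$^*$-algebra with $T(A)\neq\emptyset$. If $A$ or $A^\omega$ has finite real rank, then $A$ has property (RP).
\end{lemma}
\begin{proof}
Suppose that $A$ or $A^\omega$ has real rank less than $K$. We verify Definition \ref{DefRP} for this $K$ and for every positive contraction $c$. Let $r_k$ and $\eps$ be given. Put $c'=(c-\eps)_+$ and $e=g_\eps(c)$, so that $c'e=c'$ and $e\in Ac$. Define
\[
h_k=er_k+r_k^*e,\qquad k=1,\dots,K.
\]
There are self-adjoint $t_k\in A$ with $\|t_k\|\leq\eps$, and $z_k\in A$, such that
\[
w=\sum_{k=1}^K(h_k+t_k)z_k\quad\text{satisfies}\quad\|1-w\|_{2,u}<\eps.
\]
Indeed, if $A$ has real rank less than $K$ we can arrange $w=1$. Otherwise we arrange $w=1$ in $A^\omega$, lift, and take a suitable coordinate.

Set $y_k=t_k(1-e/2)$, so that $\|y_k\|\leq\eps$. We have
\[
c'(ey_k+y_k^*e)=c't_k(1-e/2)+\tfrac12c't_ke=c't_k,
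\]
and hence
\[
c'(h_k+t_k)=c'\bigl(e(r_k+y_k)+(r_k+y_k)^*e\bigr).
\]
Fix $\tau\in T(A)$. Lemma \ref{LemRank}(i) gives
\[
\rk_\tau(c'w)\leq2\sum_{k=1}^K\rk_\tau\bigl(e(r_k+y_k)\bigr)\leq2\sum_{k=1}^K\rk_\tau\bigl(c(r_k+y_k)\bigr).
\]
Let $P$ be the range projection of $c'w$ in $\pi_\tau(A)''$. Then $(1-P)c'=(1-P)c'(1-w)$, so
\[
\tau(c)-\eps\leq\tau(c')\leq\tau(P)+\|1-w\|_{2,u}\leq\rk_\tau(c'w)+\eps.
\]
The last two displays give the required inequality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmGamma}]
In case (a), let $r$ be as in the definition of finite radius of comparison, and choose $K>2(1+r)$. If $e$ is a positive contraction with $\max_\tau\tau(e)<1/2$, then $d_\tau((1-e)\otimes1_K)>1+r$ for all $\tau$, and so $1\precsim(1-e)\otimes1_K$. Thus $A$ has property (UF), and Lemma \ref{LemUFRP} gives property (RP). Finite stable rank implies finite real rank \cite[Proposition 1.2]{BP}, so in cases (b) and (c) property (RP) follows from Lemma \ref{LemRR}. Now apply Theorem \ref{ThmRR0} and Corollary \ref{CorOrderZero}.
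\end{proof}

\begin{corollary}
Let $A$ be a unital simple infinite-dimensional C$^*$-algebra with $T(A)\neq\emptyset$. The real rank of $A^\omega$ is either $0$ or $\infty$. If $A$ is separable and nuclear, then it is $0$ exactly when $A$ has uniform property $\Gamma$.
\end{corollary}
\begin{proof}
Uniform property $\Gamma$ implies that $A^\omega$ has real rank zero by \cite[Theorem 1.4, Propositions 5.20 and 7.2]{CCEGSTW}. The rest is case (c) of Theorem \ref{ThmGamma}.
\end{proof}

\begin{remark}
The hypotheses of Theorem \ref{ThmGamma} cannot simply be dropped, by the example in \cite{Toms26}. That algebra must therefore have infinite real rank, infinite stable rank and infinite radius of comparison.

In condition (vi) of Theorem \ref{ThmMain}, the integer $m$ cannot be allowed to depend on $\gamma$. The resulting condition holds whenever the radius of comparison is finite, and there are unital simple AH algebras with finite nonzero radius of comparison \cite{Toms09}. These algebras are not $\Zjs$-absorbing. They also show that property (UF) cannot be added to the list in Theorem \ref{ThmMain}.
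\end{remark}

\end{document}
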